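\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ep}{Ep}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Universal estimates for the Loewner energy]{Universal estimates for the Loewner energy in terms of $\beta$-numbers and applications to the renormalized area}
\author{Claude}
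\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Loewner energy of a Weil-Petersson curve through infinity is comparable, with absolute constants, to the sum of the squares of its $\beta$-numbers and to the squared $L^2$ norm of the Schwarzian derivatives of its two uniformization maps. For smooth curves, it is also comparable to the deficit of the least renormalized area in hyperbolic space. It is bounded by the excess M\"obius energy, but is not comparable to it. This answers, for these quantities, Bishop's question of how the characterizations of the Weil-Petersson class compare in size. The proof counts the bad squares of the harmonic frame tangent to the curve.
\end{abstract}

\maketitle

The Loewner energy of a Jordan curve $\Gamma$ passing through $\infty$ is
\begin{equation}\label{EL}
E_L(\Gamma)=\frac1\pi\int_{\Hh}\left|\frac{f_+''}{f_+'}\right|^2+\frac1\pi\int_{\Hh}\left|\frac{f_-''}{f_-'}\right|^2,
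\end{equation}
where $f_\pm$ are conformal maps, fixing $\infty$, from the upper half-plane $\Hh$ onto the two sides of $\Gamma$. It was defined by Rohde and Wang \cite{RW} through the Loewner equation. Wang \cite{Wang} proved formula \eqref{EL} and identified $\pi E_L$ with the universal Liouville action of Takhtajan and Teo \cite{TT}. The energy is M\"obius invariant, so it makes sense for every Jordan curve. It vanishes only on circles, and the curves of finite energy are the Weil-Petersson curves.

Many other quantities are finite exactly on this class. One is the $L^2$ norm of the Schwarzian derivative \cite{Cui,TT}. Bishop \cite{Bishop} added geometric ones, among which the sum of the squares of the $\beta$-numbers of Jones \cite{Jones}, the renormalized area of minimal surfaces in $\Hh^3$, and the M\"obius energy. He also raised the question of comparing their sizes. The proofs of equivalence do not answer it. They use the quasicircle constant of $\Gamma$, or discard finitely many places where $\Gamma$ is not flat, and both steps lose control when the energy is large.

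Our main result removes all dependence on the curve. With $Sf$ the Schwarzian derivative of $f$, set
$$\cS(\Gamma)=\int_\Hh\left(|Sf_+|^2+|Sf_-|^2\right)y^2\,dx\,dy,\qquad \cB(\Gamma)=\sum_Q\beta(Q)^2 .$$
The sum runs over all dyadic squares, and $\beta(Q)$ measures the distance from $\Gamma\cap3Q$ to a line, relative to the size of $Q$ (see Section \ref{notdef}).

\begin{theo}\label{main}
There is an absolute constant $C$ such that every Weil-Petersson curve $\Gamma$ through $\infty$ satisfies
$$C^{-1}\cS(\Gamma)\le E_L(\Gamma)\le C\,\cS(\Gamma)\qquad\text{and}\qquad C^{-1}\cB(\Gamma)\le E_L(\Gamma)\le C\,\cB(\Gamma).$$
\end{theo}

For a smooth Jordan curve $\Gamma\subset\C$, let $\cA(\Gamma)$ be the infimum of the renormalized area among surfaces of $\Hh^3$ asymptotic to $\Gamma$, and let $\cA_0(\Gamma)$ be the infimum among disks. Both equal $-2\pi$ for a circle.

\begin{theo}\label{area}
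There is an absolute constant $c>0$ such that every smooth Jordan curve $\Gamma\subset\C$ satisfies
$$c\,E_L(\Gamma)\le-2\pi-\cA_0(\Gamma)\le-2\pi-\cA(\Gamma)\le7\,E_L(\Gamma).$$
\end{theo}

The M\"obius energy $E_M$, which equals $4$ for a circle, behaves differently.

\begin{theo}\label{mob}
There is an absolute constant $C$ such that every Weil-Petersson curve $\Gamma\subset\C$ satisfies $E_L(\Gamma)\le C(E_M(\Gamma)-4)$. No reverse inequality holds: for large $N$, there are curves $\Gamma_N$ with $E_L(\Gamma_N)\le CN^2$ and $E_M(\Gamma_N)\ge C^{-1}N^2\ln N$.
\end{theo}

The strategy comes from the work of Laurain and Petrides \cite{LP} on the Ginzburg-Landau energy in rough domains. They read $\int|f''/f'|^2$ as the energy of a harmonic frame extending the tangent vector of $\Gamma$ (see also Michelat and Wang \cite{MW}). To deal with the rough boundary, they pull the problem back by the uniformization, where Koebe's theorem controls the weight $|f'|^2$. This allows them to show that each bad disk carries a quantum of energy, and so to count the bad disks. We apply this scheme to the frame itself, without the Ginzburg-Landau equation. A square is bad if the frame turns by a definite amount at its scale. By Koebe's theorem, a bad square costs a bounded amount of energy, however complicated the curve is. The problem is to count bad squares in terms of $\cS$ or $\cB$.

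The difficulty is that a bad square need not carry any quantum of $\cS$ or of $\cB$. The main new step, Proposition \ref{eta}, shows that when it does not, the frame has an arbitrarily large amount of weighted energy at smaller scales nearby. Such squares are therefore few compared with the total energy, and their contribution can be absorbed. The argument is by compactness, so the constants $c$ and $C$ are not explicit.

\section{Motivations}\label{motivations}

Three informal examples show why Theorem \ref{main} cannot follow from a comparison square by square. They are not used in the proofs.

If a smooth domain is about to touch itself from the outside, the Schwarzian derivative of its uniformization stays bounded while the energy blows up. This is why $\cS$ involves both sides. If one side of $\Gamma$ is a very thin slit, the $\beta$-numbers are small at all scales much larger than its width, although the frame turns around the tip at each of these scales. Finally, both sides may consist, down to a tiny scale, of almost round disks joined by tiny necks, as in an Apollonian packing. The Schwarzian derivative almost vanishes in each disk, whereas the frame turns in each of them. The last two situations are the ones that Proposition \ref{eta} has to handle.

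Schwarzian derivatives and $\beta$-numbers were first compared by Bishop and Jones \cite{BJ}, in connection with rectifiability. Their sums are weighted by the size of the squares. We also use an energy weighted by a power of the distance to the curve, as an auxiliary tool.

Theorem \ref{area} concerns the expression of the Loewner energy in hyperbolic geometry. Bridgeman, Bromberg, Vargas Pallete and Wang \cite{BBVW} identified it, for smooth curves, with a renormalized volume. The renormalized area of Graham and Witten \cite{GW} is a different invariant. Alexakis and Mazzeo \cite{AM} showed that for a minimal surface $\Sigma$ it equals
$$-2\pi\chi(\Sigma)-\frac12\int_\Sigma|\mathrm{II}|^2,$$
so it is a Willmore energy up to sign and a topological term. A quantitative link between the Loewner and Willmore energies is mentioned as a motivation in \cite{LP}, but is not studied there. To our knowledge, no two-sided estimate with absolute constants was known. Solanes \cite{Sol} bounded the total curvature of such surfaces in terms of their boundary by integral geometry. Our proof of the last inequality of Theorem \ref{area} is a version of that idea, written with a calibration.

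\section{Notations and definitions}\label{notdef}

\begin{itemize}[label={-}]
\item $\D_t(x)$ is the open disk of center $x$ and radius $t$, $\D_t=\D_t(0)$, $\D=\D_1$, and $dA$ is the Lebesgue measure.
\item $X\lesssim Y$ means $X\le CY$ with $C$ absolute. $X\simeq Y$ means $X\lesssim Y\lesssim X$. A constant $C_R$ depends only on $R$.
\item A dyadic square $Q$ has center $x_Q$ and side $\ell_Q$, and $3Q$ is the concentric closed square of side $3\ell_Q$. We write $\cQ$ for the set of squares with $\Gamma\cap3Q\neq\emptyset$.
\item A dyadic interval $J\subset\R$ has center $x_J$, and $3J$ is the concentric closed interval of length $3|J|$. We set $z_J=x_J+i|J|$ and $W_J=\overline J\times[|J|/2,|J|]$.
\end{itemize}

\begin{defi}[$\beta$-numbers]
With infima taken over all lines $\Lambda$, we set
$$\beta(Q)=\frac1{\ell_Q}\inf_\Lambda\sup_{p\in\Gamma\cap3Q}\dist(p,\Lambda),\qquad \beta(x,t)=\frac1t\inf_\Lambda\sup_{p\in\Gamma\cap\D_t(x)}\dist(p,\Lambda),$$
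and $\beta(Q)=0$ if $Q\notin\cQ$.
\end{defi}

If $x\in Q$ and $t\le\ell_Q<2t$, then $\D_t(x)\subset3Q$, so that
\begin{equation}\label{ballsquare}
\beta(x,t)\le2\beta(Q).
\end{equation}

Let $\Gamma$ be a Weil-Petersson curve through $\infty$, with sides $\Omega_\pm$. It is locally rectifiable \cite{Bishop}, and $f_\pm$ extend to homeomorphisms of the closures in the sphere. For $f=f_\pm$, $z=x+iy\in\Hh$ and $w=f(z)$, we set
$$d(w)=\dist(w,\Gamma),\quad r(w)=y|f'(z)|,\quad a(w)=y\left|\frac{f''}{f'}(z)\right|,\quad s(w)=y^2|Sf(z)|.$$
These functions on $\C\setminus\Gamma$ do not change if $f$ is precomposed with an affine automorphism of $\Hh$. The hyperbolic metric of $\Omega_\pm$ is $|dw|/r$, and its area element is $dm=r^{-2}dA$. The theorems of Koebe and Kraus-Nehari \cite{Pom} give
\begin{equation}\label{koebe}
r/2\le d\le2r,\qquad a\le3,\qquad s\le3/2 .
\end{equation}

\begin{defi}[frame energy, rays]
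The frame of $\Gamma$ is the unit vector field $e=(f'/|f'|)\circ f^{-1}$ on $\Omega_\pm$. Its energy measure is $d\mu=|\nabla e|^2dA=a^2dm$. A ray is a curve $t\mapsto f(x+i\exp t)$, $t\ge t_0\ge-\infty$. It follows the field $ie$ to $\infty$, and $t$ is the hyperbolic arc length.
\end{defi}

Thus
$$\cI:=\pi E_L(\Gamma)=\int a^2dm<\infty,\qquad\cS=\int s^2dm .$$
Both $s$ and $m$ are M\"obius invariant, so $\cS$ is also defined for bounded curves.

For $Q\in\cQ$ and $R\ge1$, let
$$X_R(Q)=\{w\;;\;|w-x_Q|\le R\ell_Q,\ d(w)\ge\ell_Q/R\}.$$
On this set $\ell_Q/R\le d\le(R+3)\ell_Q$. By \eqref{koebe}, $f(W_J)$ has diameter $\simeq r$ and area $\simeq r^2$, where $r$ is evaluated at any of its points. Hence:
\begin{equation}\label{whitney}
\begin{gathered}
m(X_R(Q))\le C_R,\qquad X_R(Q)\text{ meets at most $C_R$ sets }f_\pm(W_J),\\
\text{and each point lies in at most $C_R$ sets }X_R(Q).
\end{gathered}
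\end{equation}
The sets $X_2(Q)$ cover $\C\setminus\Gamma$. Indeed, given $w$, it suffices to take $Q$ containing a point of $\Gamma$ nearest to $w$, with $d(w)\le\ell_Q<2d(w)$.

We write $\Hh^3=\{(Z,\xi)\in\C\times(0,\infty)\}$, with the metric $\xi^{-2}(|dZ|^2+d\xi^2)$.

\begin{defi}[renormalized area]
Let $\Gamma\subset\C$ be a smooth Jordan curve of length $|\Gamma|$, and let $\Sigma$ be a compact orientable surface with one boundary circle. A $C^2$ map $U=(Z,\xi):\Sigma\to\C\times[0,\infty)$ is admissible if $\xi>0$ in the interior, if $U$ maps $\partial\Sigma$ diffeomorphically onto $\Gamma\times\{0\}$, and if along $\partial\Sigma$ it is an immersion orthogonal to $\C\times\{0\}$. We set
$$\cA(U)=\lim_{\eps\to0}\left(\mathrm{Area}\big(U|_{\{\xi>\eps\}}\big)-\frac{|\Gamma|}\eps\right),$$
where the area is hyperbolic and counted with multiplicity. Then $\cA(\Gamma)$ is the infimum of $\cA(U)$, and $\cA_0(\Gamma)$ is the infimum when $\Sigma$ is a disk.
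\end{defi}

Near its boundary, $U$ is a normal graph over the cylinder $\Gamma\times[0,\infty)$, with height $O(\xi^2)$ and gradient $O(\xi)$. Its area element is that of the cylinder times $1+O(\xi^2)$, so the limit exists. Interpolating between two such graphs on $\{\eps<\xi<2\eps\}$ changes the area by $O(\eps)$. Therefore $\cA(\Gamma)$ is the renormalized area of an area minimizing surface asymptotic to $\Gamma$, as in \cite{AM}.

We shall use the following two results.

\begin{theo}[\cite{TT,Wang}]\label{grunsky}
Let $F$ map $\D$ conformally onto the interior of a Weil-Petersson curve $\Gamma\subset\C$, and let $G$ be the integral operator on $L^2(\D)$ with kernel
$$k(z,\zeta)=\frac1\pi\left(\frac{F'(z)F'(\zeta)}{(F(z)-F(\zeta))^2}-\frac1{(z-\zeta)^2}\right).$$
Then $E_L(\Gamma)=-12\ln\det(\mathrm{Id}-GG^*)$. In particular, $E_L(\Gamma)\ge12\int_\D\int_\D|k|^2$.
\end{theo}

\begin{theo}[\cite{FHW}]\label{fhw}
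For a locally rectifiable curve with intrinsic distance $d_\Gamma$, let
$$E_M(\Gamma)=\int_\Gamma\int_\Gamma\left(\frac1{|p-q|^2}-\frac1{d_\Gamma(p,q)^2}\right)|dp|\,|dq| .$$
If $\Gamma\subset\C$ is a rectifiable Jordan curve and the M\"obius map $T$ sends a point of $\Gamma$ to $\infty$, then $E_M(T\Gamma)=E_M(\Gamma)-4$.
\end{theo}

\section{Proof of Theorem \ref{main}}

\subsection{Limits of curves with bounded weighted energy}

For $Q\in\cQ$ and $M\ge100$, we define
$$\Theta_M(Q)=\int_{\D_{M\ell_Q}(x_Q)}\left(\frac d{\ell_Q}\right)^{1/2}d\mu .$$
A point $w$ lies in $\D_{M\ell_Q}(x_Q)$ for $O(M^2)$ squares $Q\in\cQ$ of each size, and only if $\ell_Q\ge d(w)/(M+3)$. Summing a geometric series, we get
\begin{equation}\label{sumtheta}
\sum_{Q\in\cQ}\Theta_M(Q)\le C_M\,\cI .
\end{equation}

Let $\Gamma_n$ be Weil-Petersson curves through $\infty$, with squares $Q_n$ such that $\Theta_M(Q_n)\le\lambda$. After similarities, $x_{Q_n}=0$ and $\ell_{Q_n}=1$. Hence
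\begin{equation}\label{hyp}
\Gamma_n\cap\overline{\D_3}\ne\emptyset,\qquad\int_{\D_M}d_n^{1/2}d\mu_n\le\lambda .
\end{equation}
Along a subsequence, $\Gamma_n$ converges for the Hausdorff distance of the sphere to a continuum $K\cup\{\infty\}$, where $K\subset\C$ meets $\overline{\D_3}$. Then $d_n\to d:=\dist(\cdot,K)$ locally uniformly.

After a diagonal extraction, each component $D$ of $\C\setminus K$ has a \emph{sign} $\sigma$: every compact subset of $D$ lies in $\Omega_{\sigma,n}$ for large $n$. Given $w_0\in D$, we normalize $f_n=f_{\sigma,n}$ by an affine automorphism of $\Hh$ so that $f_n(i)=w_0$. By Carath\'eodory's kernel theorem and a further extraction, $f_n$ converges locally uniformly to a conformal map $f_D:\Hh\to D$, and $f_n^{-1}\to f_D^{-1}$. The functions $r_n,a_n,s_n$ converge locally uniformly in $D$ to the functions $r,a,s$ defined by $f_D$. Notice that $f_D$ need not fix $\infty$.

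\begin{lem}\label{limit}
Under \eqref{hyp}, the following properties hold.
\begin{enumerate}[label=(\roman*)]
\item There is $c=c(M,\lambda)>0$ such that every ray of $\Gamma_n$ starting in $\D_{M/8}$ contains a point of $\overline{\D_{M/4}}$ where $d_n\ge c$. In particular, components of both signs meet $\overline{\D_{M/4}}$.
\item $K\cap\D_{M/2}$ has zero area.
\item The components that meet $\D_4$ and are round disks of radius less than $1$ have summable radii.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $n$ in the computations. Let $b=y\im(f''/f')$, so that $|b|\le a$ and $y\partial_y\ln|f'|=-b$.

(i) Consider an arc $t\in[t_1,t_2]$ of the ray, going from a point of $\D_{M/8}$ to its first exit from $\D_{M/4}$. Its length is $L=\int r\,dt\ge M/8$. Let $\varrho$ be the maximum of $r$ on this arc. Since $\frac{dr}{dt}=r(1-b)$,
$$L\le\varrho+\int ra\,dt\le\varrho+\frac L2+\frac{\varrho^{1/2}}2\int r^{1/2}a^2dt .$$
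Let $V(w)$ be the hyperbolic disk of center $w$ and radius $1/10$. By \eqref{koebe} and the mean value inequality for $|f''/f'|^2$,
$$(r^{1/2}a^2)(w)\lesssim\int_{V(w)}d^{1/2}d\mu .$$
For $w$ on the arc, \eqref{koebe} gives $V(w)\subset\D_{d(w)}(w)\subset\D_M$. The ray is a geodesic, so a given point belongs to $V(w(t))$ during a time at most $1/5$. Hence $\int r^{1/2}a^2dt\lesssim\lambda$, and $M\lesssim\varrho+\lambda\varrho^{1/2}$. This bounds $\varrho$ from below. Rays of both sides start in $\overline{\D_3}$, which gives the last assertion.

(ii) Let $\phi\in C_c^\infty(\D_M,[0,1])$ be equal to $1$ on $\D_{M/2}$. The function $\Phi=(\phi\circ f)\,y^{1/2}|f'|^{3/2}$ is nonnegative and has bounded support in $\Hh$. Thus $\int_{y>y_0}\partial_y\Phi\le0$ for every $y_0>0$. Moreover,
$$\partial_y\Phi\ge\left(\frac{1-3b}2\,\phi\,r^{-1/2}-|\nabla\phi|\,r^{1/2}\right)|f'|^2,\qquad1-3b\ge\frac12-\frac92a^2 .$$
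Letting $y_0\to0$ and changing variables, we obtain
$$\int_{\Omega_\pm}\phi\,r^{-1/2}dA\le9\int\phi\,r^{3/2}d\mu+4\int|\nabla\phi|\,r^{1/2}dA\le C_M(\lambda+1).$$
Since $\Gamma_n$ has zero area, $\int_{\D_{M/2}}d_n^{-1/2}dA$ is bounded. By Fatou's lemma, $d^{-1/2}$ is integrable on $\D_{M/2}$.

(iii) Such a disk $D$, of radius $\rho$, lies in $\D_M$. Up to a similarity and an affine automorphism of $\Hh$, $f_D$ is one fixed M\"obius map, which is not affine. Thus $\int_Dd^{1/2}a^2dm\simeq\rho^{1/2}$. Fatou's lemma gives $\sum\rho\le\sum\rho^{1/2}\lesssim\lambda$.
\end{proof}

\subsection{Counting the bad squares}

We say that $Q\in\cQ$ is \emph{$\eps$-bad} if $a>\eps$ at some point of $X_2(Q)$, and we denote by $N_\eps$ the number of $\eps$-bad squares. We localize $\cS$ and $\cB$ by setting
$$\cS_R(Q)=\int_{X_R(Q)}s^2dm,\qquad\cB_R(Q)=\beta(x_Q,R\ell_Q)^2 .$$
By \eqref{ballsquare} and \eqref{whitney},
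\begin{equation}\label{sumloc}
\sum_{Q\in\cQ}\cS_R(Q)\le C_R\,\cS,\qquad\sum_{Q\in\cQ}\cB_R(Q)\le C_R\,\cB .
\end{equation}
The next proposition plays the role of $\eta$-compactness. It is essential that $M$ does not depend on $\lambda$.

\begin{prop}\label{eta}
Let $\eps>0$ and $M=100+80/\eps$. For every $\lambda>0$ there is $R\ge1$, depending only on $\eps$ and $\lambda$, such that every $\eps$-bad square $Q$ with $\Theta_M(Q)\le\lambda$ satisfies
$$\cS_R(Q)\ge R^{-4}\qquad\text{and}\qquad\cB_R(Q)\ge R^{-4}.$$
\end{prop}

\begin{proof}
Assume that for each $R=n$ there is a counterexample $(\Gamma_n,Q_n)$, and pass to the limit as above. We may assume that the same inequality fails for all $n$. Since $Q_n$ is $\eps$-bad, there is a point $w_0$ with
$$|w_0|\le2,\qquad1/2\le d(w_0)\le5,\qquad a(w_0)\ge\eps .$$

\medskip
{\sc Step 1}: \emph{$K$ is a line.}

Suppose that $\cB_n(Q_n)<n^{-4}$. Then $\Gamma_n\cap\D_n$ lies within distance $1/n$ of a line, so $K$ is contained in a line. By Lemma \ref{limit}(i), $\C\setminus K$ is disconnected. Thus $K$ is the whole line.

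Suppose now that $\cS_n(Q_n)<n^{-4}$. Then each $f_D$ is a M\"obius map, so each component of $\C\setminus K$ is a disk or a half-plane. We use a classical argument on disk packings, see \cite{Wes}. The set $K\cap\D_4$ contains a nontrivial continuum. Up to exchanging the axes, the horizontal chords of $\D_4$ that meet $K$ therefore form a set of positive measure.

Only finitely many half-planes or disks of radius at least $1$ meet $\D_4$. By Lemma \ref{limit}(ii), (iii) and Fubini's theorem, almost every horizontal chord meets finitely many components, and meets $K$ in a set of zero length. Each component cuts at most one interval on such a chord. Hence every point of $K$ on the chord is a common boundary point of two distinct components.

There are uncountably many such points, and countably many pairs of components. So two components have at least two boundary points in common in $\C$. They must be complementary half-planes, and $K$ is a line.

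\medskip
{\sc Step 2}: \emph{Conclusion.}

Let $D$ be the half-plane containing $w_0$, and normalize $f_n(i)=w_0$. By Lemma \ref{limit}(i), the other half-plane has the opposite sign. Since $a(w_0)>0$, the M\"obius map $f_D$ is not affine. Hence $f_D(z)=p+q/(z-x_0)$ for some $p,q\in\C$ and $x_0\in\R$. We have $a(w_0)=2/|i-x_0|$ and $d(w_0)=r(w_0)=|q|/|i-x_0|^2$. Therefore
$$|p-w_0|=\frac{2d(w_0)}{a(w_0)}\le\frac{10}\eps,$$
and $p\in\D_{M/8}$.

Let $c$ be given by Lemma \ref{limit}(i). The set $P=D\cap\overline{\D_{M/4}}\cap\{d\ge c/2\}$ is compact, so the sets $f_n^{-1}(P)$ lie in a fixed compact subset of $\Hh$ for large $n$. Choose $Y$ so large that this subset lies in $\{y<Y\}$ and that $f_D(iY)\in\D_{M/8}$. For large $n$, the ray $\{f_n(iy);\ y\ge Y\}$ starts in $\D_{M/8}$. Thus it contains a point of $\overline{\D_{M/4}}$ where $d_n\ge c$. Because of its sign, this point belongs to $P$ for large $n$. This contradicts the choice of $Y$.
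\end{proof}

By Proposition \ref{eta}, \eqref{sumtheta} and \eqref{sumloc}, we have $N_\eps\le C_M\lambda^{-1}\cI+C_R\min(\cS,\cB)$. We may take $\lambda$ as large as we wish. Hence, for all $\eps,\eta>0$,
\begin{equation}\label{count}
N_\eps\le\eta\,\cI+C_{\eps,\eta}\min(\cS,\cB).
\end{equation}

\subsection{Comparison with the Schwarzian derivative}

The function $A=f''/f'$ is holomorphic and square integrable in $\Hh$. By the Paley-Wiener representation and Plancherel's formula, $\int_\Hh y^2|A'|^2=\frac12\int_\Hh|A|^2$. Since $Sf=A'-A^2/2$, we obtain
$$\cS\le\cI+\frac12\int a^4dm,\qquad\cI\le4\cS+\int a^4dm .$$
As $a\le3$, the first inequality gives $\cS\le\frac{11}2\cI$. In the second one, \eqref{whitney} gives
$$\int a^4dm\le\frac14\cI+81\,m(\{a>1/2\})\le\frac14\cI+CN_{1/2}.$$
We apply \eqref{count} with $\eta=1/(4C)$. Since $\cI$ is finite, we conclude that $\cI\lesssim\cS$.

\subsection{Comparison with the $\beta$-numbers}

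Fix a side, with uniformization $f$. For a dyadic interval $J$, let $r_J=|J||f'(z_J)|$ and
$$a_J=\max_{f(W_J)}a,\qquad\alpha_J=\frac1{r_J}\max_{z\in3J\times[0,|J|]}\big|f(z)-f(z_J)-f'(z_J)(z-z_J)\big| .$$
The $\alpha_J$ are numbers of affine approximation, in the spirit of \cite{Dor}. By the mean value inequality and \eqref{whitney},
\begin{equation}\label{aJ}
\sum_Ja_J^2\simeq\mu(f(\Hh)),\qquad\#\{J\;;\;a_J>\eps\}\lesssim N_\eps .
\end{equation}
There is an absolute $\eps_0>0$ such that, for $0<\eps\le\eps_0$, Lemma \ref{tree} provides a family of \emph{$\eps$-regular} intervals satisfying
\begin{equation}\label{reg}
\begin{gathered}
\alpha_J\lesssim\eps\ \text{ for $J$ regular},\qquad\sum_{J\text{ regular}}\alpha_J^2\lesssim\cI,\\
\#\{J\text{ not regular}\}\le3\eps^{-1}\#\{J\;;\;a_J>\eps\}.
\end{gathered}
\end{equation}
For $\eps=\eps_0$, the last number is $\lesssim\sum_Ja_J^2$. In particular,
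\begin{equation}\label{dor}
\sum_J\min(\alpha_J,1)^2\lesssim\cI .
\end{equation}

\begin{cl}\label{BI}
We have $\cB\lesssim\cI$.
\end{cl}

\begin{proof}
We first show that there is an absolute $R$ with the following property. If $Q\in\cQ$ and $\Theta_{100}(Q)\le1/R$, then some dyadic interval $J$ satisfies
\begin{equation}\label{cover}
\Gamma\cap3Q\subset f_+(3J),\qquad f_+(z_J)\in X_R(Q).
\end{equation}
Otherwise, take a counterexample for each $R=n$, and pass to the limit with $M=100$ and $\lambda=1$. If a component $D$ meets $\D_{100}$, then $a$ vanishes on an open subset of $D$. So $f_D$ is affine and $D$ is a half-plane. There are at most two disjoint half-planes. By Lemma \ref{limit}(i), exactly one such component $D$ has sign $+$.

We normalize $f_n=f_{+,n}$ so that $f_n\to f_D$. By Lemma \ref{limit}(i) again, for large $n$ all the rays of $\Omega_{+,n}$ starting on $\Gamma_n\cap\overline{\D_3}$ meet a fixed compact subset of $D$. Their preimages are vertical half-lines. Hence $f_n^{-1}(\Gamma_n\cap\overline{\D_3})\subset[-T,T]$, with $T>0$ independent of $n$. In the dyadic grid transported by the normalization, take $J\ni0$ with $T\le|J|<2T$. Then $z_J$ stays in a compact subset of $\Hh$, and \eqref{cover} holds with $R=n$ for large $n$. This is a contradiction.

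If \eqref{cover} holds, then $r_J\lesssim\ell_Q$, so $\beta(Q)\lesssim\min(\alpha_J,1)$. By \eqref{whitney}, each $J$ serves a bounded number of squares. These squares contribute $\lesssim\cI$ to $\cB$, by \eqref{dor}. The number of remaining squares of $\cQ$ is $\lesssim\cI$ by \eqref{sumtheta}, and $\beta\lesssim1$.
\end{proof}

\begin{cl}\label{IB}
We have $\cI\lesssim\cB$.
\end{cl}

\begin{proof}
Let $L\ge4$ be a power of $2$, and let $\eps=c_0/L$, where $c_0$ is a small absolute constant. Given $J$, let $\hat J\supset J$ be the dyadic interval of length $L|J|$. Assume that $\hat J$ is $\eps$-regular, and set $\hat\alpha=\alpha_{\hat J}$ and $\hat\beta=\beta(f(x_{\hat J}),2r_{\hat J})$. We prove that
\begin{equation}\label{decay}
a_J\lesssim L\hat\beta+L^{-1}\hat\alpha .
\end{equation}
After affine changes of variables, $\hat J$ has endpoints $\pm L/2$, $f(z_{\hat J})=z_{\hat J}$ and $f'(z_{\hat J})=1$. Then $g(z)=f(z)-z$ satisfies $|g|\le L\hat\alpha\lesssim c_0$ on the box $B=3\hat J\times[0,L]$. For $c_0$ small, it follows that $|f'|\ge1/2$ on $W_J$ and that $f(3\hat J)\subset\D_{2L}(f(0))$. Hence there are $\theta,\kappa\in\R$ with
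$$|\im(e^{i\theta}f(x))-\kappa|\le2L\hat\beta\qquad\text{for }x\in3\hat J .$$
In particular $|x\sin\theta-\kappa|\lesssim L(\hat\alpha+\hat\beta)$ on $3\hat J$. The harmonic function
$$v=\im(e^{i\theta}g)+x\sin\theta-\kappa$$
thus satisfies $|v|\le2L\hat\beta$ on the bottom side of $B$, and $|v|\lesssim L(\hat\alpha+\hat\beta)$ in $B$.

We split $v=v_1+v_2$, where $v_1$ is bounded, harmonic, equal to $v$ on the bottom side and to $0$ on the other sides. Interior estimates give $|\nabla^2v_1|\lesssim L\hat\beta$ on $W_J$. The function $v_2$ extends by odd reflection across the bottom side, so $|\nabla^2v_2|\lesssim L^{-1}(\hat\alpha+\hat\beta)$ on $W_J$. Since $|f''|\lesssim|\nabla^2v|$, we get \eqref{decay}.

In the original variables, let $Q\ni f(x_{\hat J})$ be the dyadic square with $2r_{\hat J}\le\ell_Q<4r_{\hat J}$. Then $\hat\beta\le2\beta(Q)$ and $f(z_{\hat J})\in X_8(Q)$. By \eqref{whitney}, the sum of $\hat\beta^2$ over the regular intervals $\hat J$ is $\lesssim\cB$. Each $\hat J$ corresponds to $L$ intervals $J$, and we use $a_J\le3$ when $\hat J$ is not regular. Summing over both sides, we deduce from \eqref{aJ}, \eqref{reg} and \eqref{decay} that
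$$\cI\lesssim L^3\cB+L^{-1}\cI+L\eps^{-1}N_\eps .$$
We first fix $L$ large, so that the second term is absorbed. We then apply \eqref{count} with $\eta$ small enough.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{The Loewner energy and the renormalized area}

In this section, $\Gamma\subset\C$ is a smooth Jordan curve and $\Omega$ is one of its two sides in the sphere. The hyperbolic metric of $\Omega$ is still written $|dw|/r$. By the Kellogg-Warschawski theorem \cite{Pom}, $r$ is smooth up to $\Gamma$, and $r=d+O(d^2)$.

\subsection{The Epstein surface}

The visual metric of the point $(Z,\xi)\in\Hh^3$ is $2\xi|d\zeta|/(|\zeta-Z|^2+\xi^2)$. Following Epstein \cite{Eps}, we let $\Ep(w)$ be the point whose visual metric agrees to first order at $w$ with the hyperbolic metric of $\Omega$. This definition is M\"obius equivariant, and it gives
\begin{equation}\label{ep}
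\Ep(w)=(w-\xi\nabla r,\ \xi),\qquad\xi=\frac{2r}{1+|\nabla r|^2}.
\end{equation}
Near $\Gamma$, we have $\xi=d+O(d^2)$, and $w-\xi\nabla r$ is within $O(d^2)$ of the projection of $w$ on $\Gamma$. Hence $\Ep:\overline\Omega\to\C\times[0,\infty)$ is an admissible disk. It need not be an immersion.

For computations at one point $w\in\Omega$, we may assume by equivariance that $w=0$ and that $\Omega=F(\D)$, where $F$ is univalent and
\begin{equation}\label{norm}
\frac1{F(z)}=\frac1z+\sum_{n\ge1}b_nz^n .
\end{equation}
Then $s(w)=\frac32|b_1|$, and we set $\vartheta(w)=\sum n|b_n|^2$. The formula for the area element below is known, see \cite{Eps,BBVW}.

\begin{lem}\label{eplem}
The area element of $\Ep$ is $|1-s^2|\,dm$, and
$$m(\{w\in\Omega\;;\;\xi(w)>\eps\})=\frac{|\Gamma|}\eps-2\pi+O(\eps).$$
\end{lem}

\begin{proof}
In the normalization \eqref{norm}, $2r(\zeta)=1-|\zeta|^2-3\re(b_1\zeta^2)+O(|\zeta|^3)$. Hence
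\begin{equation}\label{jet}
\Ep(\zeta)=\big(2\zeta+3\overline{b_1}\,\overline\zeta,\ 1\big)+O(|\zeta|^2).
\end{equation}
The Jacobian of the first component at $0$ is $4(1-s^2)$, and $dm=4\,dA$ there. This proves the first assertion.

Let $\kappa$ and $\kappa_\eps$ be the curvatures of $\Gamma$ and of $\Gamma_\eps=\{\xi=\eps\}$, computed with the normals $n$ pointing into $\Omega$ and into $\{\xi>\eps\}$. The curve $\Gamma_\eps$ is a normal graph over $\Gamma$, of height $\eps+O(\eps^2)$ in $C^1$. Thus $|\Gamma_\eps|=|\Gamma|-\eps\int_\Gamma\kappa+O(\eps^2)$ and $\int_{\Gamma_\eps}\kappa_\eps=\int_\Gamma\kappa$. On $\Gamma_\eps$ we have $\partial_nr=|\nabla r|+O(\eps^2)$, so by \eqref{ep}
$$\frac1\eps=\frac{|\nabla r|}r+\frac{(1-|\nabla r|)^2}{2r}=\frac{\partial_nr}r+O(\eps).$$
The Gauss-Bonnet formula in the disk $\{\xi>\eps\}$ now gives
$$m(\{\xi>\eps\})+2\pi=\int_{\Gamma_\eps}\left(\kappa_\eps+\frac{\partial_nr}r\right)=\frac{|\Gamma|}\eps+O(\eps).\qedhere$$
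\end{proof}

\subsection{Upper bound for the least area}

For $u\ge0$ we have $|1-u|\le1-u+u^2/2$. By Lemma \ref{eplem} and Lemma \ref{L4},
$$\cA(\Ep)+2\pi=\int_\Omega\big(|1-s^2|-1\big)dm\le\int_\Omega\left(\frac{s^4}2-s^2\right)dm\le-\frac1{28}\int_\Omega s^2dm .$$
We choose the side $\Omega$ that carries at least half of $\cS$. Since $\cS$ and $E_L$ are M\"obius invariant, Theorem \ref{main} gives
$$-2\pi-\cA_0(\Gamma)\ge\frac{\cS(\Gamma)}{56}\gtrsim E_L(\Gamma).$$
This is the first inequality of Theorem \ref{area}. The second one holds by definition.

\subsection{Lower bound for the least area}

Now let $\Omega$ be the bounded side. Let $h$ be the bounded harmonic function on $\Hh^3$ with boundary values $1$ on $\Omega$ and $-1$ on the other side. At a point $p\in\Hh^3$, let $\sigma(\theta)=\pm1$ be the boundary value seen in the unit direction $\theta$. The Poisson formula gives
\begin{equation}\label{gradh}
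\nabla h(p)=2\langle\sigma(\theta)\theta\rangle,
\end{equation}
where $\langle\cdot\rangle$ is the average over the unit sphere. For any unit vector $\nu$ we have $\langle|\theta\cdot\nu|\rangle=1/2$, so $|\nabla h|\le1$. Thus $\star dh$ is a closed $2$-form, and its integral over any surface is at most the area of that surface.

\begin{lem}\label{calib}
For a suitable orientation of $\Hh^3$, we have $\Ep^*(\star dh)\ge(1-\frac{25}4\vartheta)\,dm$. Moreover, $\int_\Omega\vartheta\,dm\le\frac\pi3E_L(\Gamma)$.
\end{lem}

\begin{proof}
We use the normalization \eqref{norm}. Let $\nu$ be the downward unit vector at $\Ep(0)=(0,1)$. By \eqref{jet}, $\Ep^*(\star dh)=(\partial_\nu h)(1-s^2)\,dm$ at $0$.

Let $E$ be the complement of the image of $1/F$. The directions where $\sigma(\theta)$ differs from the sign of $\theta\cdot\nu$ correspond, after the inversion $\zeta\mapsto1/\zeta$, to the symmetric difference $E\triangle\D$. By \eqref{gradh},
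$$0\le1-\partial_\nu h=\frac4\pi\int_{E\triangle\D}\frac{\big|1-|\zeta|^2\big|}{(1+|\zeta|^2)^3}\,dA\le\frac4\pi\left(\int_E(|\zeta|^2-1)\,dA+\frac\pi2\right).$$
By the area theorem, $E$ has area $\pi(1-\vartheta)$. We also have $F^{-2}=z^{-2}+\sum_{n\ge0}c_nz^n$, with no term in $z^{-1}$. Green's formula, used as in the area theorem, gives
$$4\int_E|\zeta|^2dA=\pi\Big(2-\sum n|c_n|^2\Big)\le2\pi .$$
Therefore $1-\partial_\nu h\le4\vartheta$. Since $s^2\le\frac94\vartheta$,
$$(\partial_\nu h)(1-s^2)\ge1-s^2-(1-\partial_\nu h)\ge1-\frac{25}4\vartheta .$$

Let $k$ be the kernel of Theorem \ref{grunsky}. The measure $|k(z,\zeta)|^2dA(z)\,dA(\zeta)$ is unchanged when $F$ is postcomposed with a M\"obius map, and it is transported by the automorphisms of $\D$. In the normalization \eqref{norm}, $k(0,\zeta)=-\frac1\pi\sum nb_n\zeta^{n-1}$, so $\int_\D|k(0,\cdot)|^2=\vartheta/\pi$. Since $dm=4\,dA$ at $0$, we get $\int_\Omega\vartheta\,dm=4\pi\int_\D\int_\D|k|^2$. We conclude with Theorem \ref{grunsky}.
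\end{proof}

Let $U$ be admissible, oriented so that its boundary runs along $\Gamma$ in the same direction as that of $\Ep$. For small $\eps$, the slices of $U$ and of $\Ep$ at height $\eps$ are normal graphs of size $O(\eps^2)$ over $\Gamma\times\{\eps\}$. The horizontal strip between them has bounded hyperbolic area. On this strip, $\xi\partial_\xi h\to0$ uniformly as $\eps\to0$. Indeed, after a dilation by $1/\eps$ around a point of $\Gamma$, the domain converges to a half-plane, whose function $h$ vanishes on the vertical plane over the boundary line. So the integral of $\star dh$ over the strip tends to $0$.

By Stokes' formula and Lemmas \ref{eplem} and \ref{calib},
\begin{align*}
\mathrm{Area}\big(U|_{\{\xi>\eps\}}\big)&\ge\int_{\{\xi>\eps\}}U^*(\star dh)=\int_{\{\xi>\eps\}}\Ep^*(\star dh)+o(1)\\
&\ge\frac{|\Gamma|}\eps-2\pi-\frac{25\pi}{12}E_L(\Gamma)+o(1).
\end{align*}
Since $25\pi/12<7$, Theorem \ref{area} is proved.

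\section{The case of the M\"obius energy}

We prove Theorem \ref{mob}. By Theorems \ref{main} and \ref{fhw}, it suffices to compare $\cB$ and $E_M$ for curves through $\infty$.

\medskip
{\sc Step 1}: \emph{We have $\cB\lesssim E_M$.}

Let $Q\in\cQ$ and $t=5\ell_Q$. Let $\gamma$ be an arc length parametrization of $\Gamma$ with $x=\gamma(0)\in3Q$, so that $3Q\subset\D_t(x)$. We claim that
\begin{equation}\label{betamob}
\beta(Q)^2\lesssim\frac1{t^2}\iint_{(\Gamma\cap\D_{12t}(x))^2}\left(1-\frac{|p-q|^2}{d_\Gamma(p,q)^2}\right)|dp|\,|dq| .
\end{equation}
The integrand is nonnegative. Suppose first that $\Gamma\cap3Q\subset\gamma([-10t,10t])$, and let $\delta=20t-|\gamma(10t)-\gamma(-10t)|$. This arc lies in the ellipse with foci $\gamma(\pm10t)$ and major axis $20t$, so $\beta(Q)^2\lesssim\delta/t$. For $p\in\gamma([-11t,-10t])$ and $q\in\gamma([10t,11t])$, we have $d_\Gamma(p,q)-|p-q|\ge\delta$. The integrand is then at least $\delta/(22t)$, and \eqref{betamob} follows.

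Otherwise, $\gamma(\tau)\in3Q$ for some $|\tau|>10t$. For $p\in\gamma([-t,t])$ and $q\in\gamma([\tau-t,\tau+t])$, we have $|p-q|\le3t$ and $d_\Gamma(p,q)\ge8t$. The right-hand side of \eqref{betamob} is then $\gtrsim1$, which proves the claim.

The integrand in \eqref{betamob}, divided by $t^2$, is the integrand of $E_M$ multiplied by $|p-q|^2/t^2$. A pair $(p,q)$ occurs for a bounded number of squares of each size, and only if $t\ge|p-q|/24$. Summing over $Q$ gives $\cB\lesssim E_M$.

\medskip
{\sc Step 2}: \emph{Construction of $\Gamma_N$.}

Join the segments $[0,N]\times\{j\}$, $1\le j\le N$, by half-circles placed alternately on the right and on the left. Connect the two ends to the real axis by arcs of length $O(N)$. This can be done so that the resulting curve $\Gamma_N$ is $C^{1,1}$, coincides with $\R$ outside $\D_{10N}$, and has an embedded tubular neighborhood of width independent of $N$.

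We estimate the contribution to $\cB(\Gamma_N)$ of the squares of side $\ell$. If $\ell\le1$, there are $O(N^2/\ell)$ squares with $\beta\ne0$, and $\beta\lesssim\ell$ for each of them. If $1\le\ell\le N$, there are $O(N^2/\ell^2)$ such squares. If $\ell\ge N$, there are $O(1)$ such squares, and $\beta\lesssim N/\ell$. Hence $\cB(\Gamma_N)\lesssim N^2$.

Let $p$ and $q$ lie on the segments $j$ and $k$, with $|j-k|\ge4$. Then $d_\Gamma(p,q)\ge3N\ge2|p-q|$. Therefore
$$E_M(\Gamma_N)\ge\frac34\sum_{|j-k|\ge4}\int_0^N\!\!\int_0^N\frac{dx\,dx'}{(x-x')^2+(j-k)^2}\gtrsim\sum_{|j-k|\ge4}\frac N{|j-k|}\gtrsim N^2\ln N .$$
This completes the proof of Theorem \ref{mob}.

\appendix
\section{Technical lemmas}

We keep the notation of \eqref{aJ}. A \emph{chain} is a sequence of dyadic intervals $J_0\supset J_1\supset\dots\supset J_k$, $k\ge0$, with $|J_j|=2^{-j}|J_0|$. An interval $J_0$ is \emph{$\eps$-rough} if it starts a chain in which more than $\eps(k+1)$ intervals satisfy $a_{J_j}>\eps$. An interval is \emph{$\eps$-regular} if neither it nor its two neighbors of the same length is $\eps$-rough.

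\begin{lem}\label{tree}
There is an absolute $\eps_0\in(0,1)$ such that \eqref{reg} holds for $0<\eps\le\eps_0$.
\end{lem}

\begin{proof}
Let $n=\#\{J;\ a_J>\eps\}$, which is finite by \eqref{aJ}. A chain as in the definition has fewer than $n/\eps$ elements, so there are finitely many rough intervals. We repeatedly select a longest rough interval that does not belong to a chain already selected, together with its chain. The selected chains have no common element. Otherwise, the first interval of the later chain would belong to the earlier one. Their total number of elements is thus at most $n/\eps$, and they contain all the rough intervals. This proves the last estimate in \eqref{reg}.

Let $J$ be regular. Let $a_{J,k}$ be the maximum of $a_{J'}$ over the dyadic intervals $J'\subset3J$ of length $2^{-k}|J|$, and let $\varphi=\log(f'/f'(z_J))$. We have $a_{J,0}\le\eps$. Take a chain starting at $J$ or at one of its neighbors, and $z\in W_{J_k}$. We integrate $\varphi'=f''/f'$ from $z_J$ to $z$, first horizontally and then vertically. This gives
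$$|\varphi(z)|\lesssim a_{J,0}+\sum_{j\le k}a_{J_j}\lesssim\min\Big(\eps(k+1),\ \sum_{j\le k}a_{J,j}\Big),$$
where we used $a\le3$ and the fact that $J_0$ is not rough. If $\eps_0$ is small, then $e^{|\varphi(z)|}\le2^{(k+1)/2}$, and so $|e^{\varphi(z)}-1|\lesssim2^{k/2}|\varphi(z)|$.

We now integrate $f'-f'(z_J)=f'(z_J)(e^\varphi-1)$ along the same paths. The part at level $k$ has length $\lesssim2^{-k}|J|$. Hence
$$\alpha_J\lesssim\min\Big(\eps,\ \sum_{k\ge0}2^{-k/2}a_{J,k}\Big).$$
By the Cauchy-Schwarz inequality, $\alpha_J^2\lesssim\sum_k2^{-k/2}a_{J,k}^2$. Finally, for each $k$ we have $\sum_Ja_{J,k}^2\le3\sum_Ja_J^2\lesssim\cI$.
\end{proof}

The bound $s\le3/2$ gives the next inequality with the constant $9/4$, whereas we need a constant smaller than $2$. The improvement comes from the hyperbolic isoperimetric inequality. It is an integrated form of the level set argument of Nicola and Tilli \cite{NT} and Kulikov \cite{Kul}.

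\begin{lem}\label{L4}
If $\Omega$ is a side of a smooth Jordan curve, then
$$\int_\Omega s^4dm\le\frac{27}{14}\int_\Omega s^2dm .$$
\end{lem}

\begin{proof}
We may assume that $s\not\equiv0$. All the operators and norms below are hyperbolic. Let $u=s^2$, $u_0=9/4$ and $\Psi=u_0u-u^2/2$, so that $0\le u\le u_0$ and $\Psi\ge0$. In the disk model, $u$ and $|\nabla u|$ are $O((1-|z|)^4)$, so the integrations by parts below have no boundary terms.

The Schwarzian derivative is holomorphic, so $\Delta\ln u=-4$ outside the zeros of $u$. The vector field $\Psi\nabla\ln u=(u_0-u/2)\nabla u$ is smooth, and its divergence has zero integral. Hence
$$\int(u_0-u)\frac{|\nabla u|^2}u\,dm=4\int\Psi\,dm .$$
The hyperbolic plane carries a unit vector field of divergence $1$, namely $-y\partial_y$ in $\Hh$. Therefore
$$\int\Psi\,dm\le\int|\nabla\Psi|\,dm=\int(u_0-u)|\nabla u|\,dm\le\left(\int u(u_0-u)\,dm\right)^{\frac12}\left(4\int\Psi\,dm\right)^{\frac12}.$$
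Thus $\int\Psi\,dm\le4\int u(u_0-u)\,dm$, that is, $\frac72\int u^2dm\le3u_0\int u\,dm$.
\end{proof}

\end{document}
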